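\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Diff}{\operatorname{Diff}^\infty}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\hat f}

\title{Hyperbolicity and continuity of Lyapunov exponents for generic $\cC^\infty$ diffeomorphisms in any dimension}
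\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed manifold of any dimension, we show that a generic $\cC^\infty$ diffeomorphism either has zero topological entropy, or lies in an open set where all measures of maximal entropy are hyperbolic and the sum of the positive Lyapunov exponents is entropically continuous at these measures. No domination and no entropy gap is assumed. It follows that a generic $\cC^\infty$ diffeomorphism with positive entropy is strongly positively recurrent. In particular it has finitely many ergodic measures of maximal entropy, and they are exponentially mixing up to a period.
\end{abstract}

\section{Introduction}

For smooth systems in low dimension, convergence of the entropy to its maximum forces convergence of the Lyapunov exponents. This entropic continuity was proved for surface diffeomorphisms by Buzzi--Crovisier--Sarig \cite{BCS2} and Burguet \cite{B}, and for one-dimensional maps by Delplanque--Li \cite{DL1}, who expected an analogue in every dimension. On surfaces it yields the exponential mixing of the measures of maximal entropy \cite{BCS3}. It also recovers their finiteness, a question of Newhouse first answered in \cite{BCS1}.

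In higher dimension, entropic continuity has been obtained under an entropy gap. Delplanque--Li \cite{DL2} treat maps of a $d$-manifold whose entropy exceeds $d-1$ times the growth rate of the derivative. Burguet--Liao--Tong \cite{BLT} treat diffeomorphisms whose entropy exceeds the second largest growth rate of the exterior powers of the derivative, and they show that continuity can fail at the threshold. When $d\ge3$ their condition fails on open sets, for example in the presence of a strong source. Without a gap, measures of maximal entropy may even have zero exponents. These have been removed by smooth perturbations in some partially hyperbolic classes with one-dimensional center \cite{RRTU,BFT}, by means of the invariance principle \cite{AV}.

We prove here that for generic $\cC^\infty$ diffeomorphisms, in every dimension, positive entropy is the only hypothesis needed.

\subsection{Statements of the main results}

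Let $M$ be a closed manifold of dimension $d$, and give $\Diff(M)$ the $\cC^\infty$ topology. For an invariant probability measure $\mu$, let $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ be the Lyapunov exponents, and put
$$
\lambda_i(\mu)=\int\lambda_i\,d\mu,\qquad \Lambda_j(\mu)=\sum_{i\le j}\lambda_i(\mu),\qquad \Lambda^+(\mu)=\int\sum_i\max(\lambda_i,0)\,d\mu .
$$
The \emph{index} of a point, or of an ergodic measure, is its number of positive exponents. An ergodic measure is \emph{$\chi$-hyperbolic} if it has no exponent in $[-\chi,\chi]$, and \emph{hyperbolic} if this holds for some $\chi>0$. We write m.m.e.\ for measure of maximal entropy. We borrow the next notion from \cite{DL1}.

\begin{definition}
A sequence $(f_n,\nu_n)$ \emph{approximates $f$ in entropy, with limit $\mu$,} if $f_n\to f$ in $\Diff(M)$, each $\nu_n$ is ergodic for $f_n$, $\nu_n\to\mu$ weakly-$*$, and $h_{f_n}(\nu_n)\to\htop(f)$.
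\end{definition}

The limit $\mu$ is then an m.m.e., by the upper semi-continuity of entropy \cite{Ne}.

\begin{theorem}\label{th:main}
There is an open set $\cO\subset\Diff(M)$ of diffeomorphisms with positive entropy such that $\cO\cup\{\htop=0\}$ is a dense $G_\delta$ subset of $\Diff(M)$, and such that the following holds. For each $f\in\cO$ there is $\chi>0$ such that, whenever $(f_n,\nu_n)$ approximates $f$ in entropy with limit $\mu$,
\begin{itemize}
\item[1)] there is $k$ with $\lambda_k(x)>\chi>-\chi>\lambda_{k+1}(x)$ for $\mu$-a.e.\ $x$;
\item[2)] $\nu_n$ is hyperbolic of index $k$ for large $n$, and $\Lambda^+(\nu_n)\to\Lambda^+(\mu)$.
\end{itemize}
For $f$ in a dense $G_\delta$ subset of $\cO$ we also have
\begin{itemize}
\item[3)] $\lambda_i(\nu_n)\to\lambda_i(\mu)$ for every $1\le i\le d$.
\end{itemize}
\end{theorem}

Taking constant sequences, we see that every ergodic m.m.e.\ of $f\in\cO$ is hyperbolic.

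\begin{remark}
The set $\cO$ is open and dense in the interior of $\{\htop>0\}$. An exceptional set is unavoidable: item 1) fails for the product of an Anosov map with a rotation, and item 2) fails for the sharpness examples on $\mathbb T^4$ in \cite{BLT}. We do not treat non-invertible maps.
\end{remark}

\begin{corollary}[Continuity of the topological entropy]\label{cor:htop}
The function $\htop$ is continuous on $\cO$.
\end{corollary}

\begin{proof}
It is upper semi-continuous on $\Diff(M)$ \cite{Yo,Ne}. A hyperbolic ergodic measure is approximated in entropy by horseshoes \cite{Ka,ACW}, and horseshoes persist. Hence $\htop$ is continuous at any diffeomorphism that has a hyperbolic ergodic m.m.e.
\end{proof}

\subsection{Consequences for measures of maximal entropy}

A diffeomorphism is \emph{strongly positively recurrent} (SPR) if there is $\chi>0$ such that, for every $\eps>0$, some $(\chi,\eps)$-Pesin block has mass bounded away from zero for all ergodic measures with entropy close enough to $\htop(f)$.

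\begin{theorem}[Theorems 3.1, C and E from \cite{BCS3}]\label{th:BCS}
Let $f\in\Diff(M)$ have positive entropy. Suppose that for some $\chi>0$, items 1) and 2) above hold for all sequences with $f_n=f$. Then $f$ is SPR and has finitely many ergodic m.m.e.'s. Each of them has a period $p$ such that its ergodic components for $f^p$ have exponential decay of correlations for H\"older observables. Each satisfies the almost sure invariance principle for these observables.
\end{theorem}

Together with Theorem \ref{th:main}, this answers the finiteness question generically in all dimensions.

\begin{corollary}[Generic finiteness and exponential mixing]
A generic $f\in\Diff(M)$ either has zero topological entropy, or has a neighborhood in which every diffeomorphism is SPR and has finitely many ergodic m.m.e.'s, all hyperbolic and exponentially mixing up to a period.
\end{corollary}

\subsection{Ideas of the proof}

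We perturb a given map at random and at all scales, in the spirit of Tsujii \cite{Ts} and Kaloshin--Hunt \cite{KH}. When the entropy is positive, most orbit segments in a finite family pass through a small ball that the others avoid. We prove this by a compression argument of the kind used in \cite{OW}. Sums over orbit segments then behave like sums of independent random variables.

The main step is to exclude zero exponents. Suppose that an ergodic m.m.e.\ has $k$ positive and $k'>k$ non-negative exponents, and let $h=\htop(f)$. We consider the holomorphic function
$$
t\longmapsto\int |\det df^n|_E|^{1-t}\,|\det df^n|_{E'}|^{t},
$$
where we integrate, with a cutoff, over flags $E\subset E'$ of dimensions $k$ and $k'$. As in Kozlovski's formula \cite{Ko}, it grows at rate at most $h$ on the strip $0\le\operatorname{Re}t\le1$. Because of the zero exponents, the argument of Przytycki's inequality \cite{Pr} shows that the rate at $t=1/2$ is $h$. On the other hand, we prove an estimate of Dolgopyat type \cite{Do}: the rate is smaller than $h$ on a segment of the imaginary axis. These three facts contradict the two-constants theorem. For the last estimate we use norms modelled on those of Gou\"ezel--Liverani \cite{GL}, and hyperbolic times as in \cite{Al,DL1}.

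For the continuity of the exponents we lift the dynamics to Grassmann bundles, following \cite{BCS2}. If exponents were lost in the limit, the lifted limit measure would have a larger index than the approximating measures. Its entropy would then be carried by discs of too small a dimension, and we show that almost surely this does not happen.

\subsection{Organization of the paper}

Section \ref{sec:pre} introduces the random perturbation and proves the independence lemma. Section \ref{sec:op} estimates a twisted transfer operator over one block of time. Section \ref{sec:hyp} excludes zero exponents. Section \ref{sec:thin} bounds the entropy carried by discs of small dimension. Section \ref{sec:proof} completes the proof of Theorem \ref{th:main}.

\subsection{Notations}

All manifolds are embedded in Euclidean spaces, and $M\subset\R^D$. A \emph{flag bundle} $\pi:N\to M$ is a bundle of partial flags in $TM$. This includes $M$ itself and the bundle $\Gr_j$ of $j$-planes. The lift of $f$ to $N$ is $\hf$. The conorm of a linear map $A$ is $\min_{|v|=1}|Av|$. Intervals of time consist of integers.

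The $(n,\rho)$-ball $B(z,n,\rho)$ is the set of points whose orbit stays $\rho$-close to that of $z$ at times $0,\dots,n$. We write $\|\sigma\|_r$ for the largest supremum norm of the derivatives of $\sigma$ of orders $1,\dots,r$. A \emph{unit $\cC^r$ $k$-disc} is a map $\sigma:[0,1]^k\to N$ with $\|\sigma\|_r\le1$. Given a diffeomorphism $F$ of $N$, an \emph{$n$-chart} of $\sigma$ is a $\cC^r$ map $\gamma$ of the cube to itself such that $F^j\circ\sigma\circ\gamma$ is a unit $\cC^r$ disc for $0\le j\le n$.

\section{Preliminary construction}\label{sec:pre}

\subsection{Reparametrizations}

\begin{theorem}[Yomdin \cite{Yo}; see also \cite{Gr,Bu}]\label{th:Y}
Let $N$ be a closed manifold, $\cK\subset\Diff(N)$ a compact set and $\eps>0$. For every large $r$ there are $\varrho,C>0$ such that, for all $F$ near $\cK$, all unit $\cC^r$ discs $\sigma$ and all $z,n$, the set $\sigma^{-1}B(z,n,\varrho)$ is covered by the images of at most $Ce^{\eps n}$ $n$-charts.
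\end{theorem}

\begin{lemma}\label{le:Y}
Let $\cK\subset\Diff(M)$ be compact, $N$ a flag bundle and $\eps>0$. For large $r$ there are $\varrho,C>0$ such that, for all $f\in\cK$ and every ball $B=B(x,n,\varrho)\subset M$,
\begin{itemize}
\item[i)] $\pi^{-1}B$ is covered by $Ce^{\eps n}\rho^{-\dim N}$ $(n,\rho)$-balls, for all $\rho\le1$;
\item[ii)] $\int_{\sigma^{-1}B}\|\wedge^kd(f^n\circ\sigma)\|\le Ce^{\eps n}$ for unit $\cC^r$ $k$-discs $\sigma$ in $M$, and $\int_B\|\wedge^kdf^n\|\le Ce^{\eps n}$.
\end{itemize}
In particular $\htop(\hf)=\htop(f)$. Moreover,
\begin{itemize}
\item[iii)] if $\htop(f)<H$ and $\varrho'>0$, there is $C$ such that $M$ is covered by $Ce^{nH}$ $(n,\varrho')$-balls, for all $n$ and all maps near $f$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in ii) is immediate from Theorem \ref{th:Y}. The second follows by integrating over coordinate $k$-planes. For iii), cut time into blocks of a fixed large length.

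For i), note that over a single orbit $\hf$ acts on flags by linear maps. The itineraries of length $n$ through a semi-algebraic partition of the fibre are determined by the signs of $O(n)$ polynomials of bounded degree, so their number is polynomial in $n$. Now use continuity on blocks of a fixed large length. For any prescribed radius, if $\varrho$ is small, $\pi^{-1}B$ is covered by $Ce^{\eps n/2}$ Bowen balls of that radius. Apply Theorem \ref{th:Y} in $N$ to each of them, and subdivide the charts.
\end{proof}

\subsection{Random perturbations and words}

Fix $f_0\in\Diff(M)$. Let $\Pi$ be the retraction of a tubular neighborhood onto $M$. Let $\Theta$ be the space of affine maps of $\R^D$, and $D'=\dim\Theta$. For $m\ge1$ put
$$
\rho_m=e^{-m^{1/4}},\qquad T_m=\lceil m^{1/2}\rceil,\qquad \iota_m=e^{-m^{3/4}} .
$$
Let $Y_m$ be a maximal $\rho_m$-separated subset of $M$. Let $\beta$ be a smooth function equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Let $\omega=(\theta_{m,y})_{m,\,y\in Y_m}$ be independent random elements of $\Theta$, with a common smooth and compactly supported density. Define
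$$
f_\omega(x)=\Pi\Big(f_0(x)+\sum_{m\ge m_*}\sum_{y\in Y_m}\iota_m\,\beta\big(|x-y|/\rho_m\big)\,\theta_{m,y}(x)\Big).
$$
We have $\sum_m\iota_m\rho_m^{-r}<\infty$ for every $r$. So for large $m_*$ all these maps, including those with some parameters set to zero, lie in a compact subset $\cK$ of any prescribed neighborhood of $f_0$. Let $e^\Gamma$ be a strict bound for the Lipschitz constants of $\hf^{\pm1}$, for $f\in\cK$ and all flag bundles.

To study orbits of length $m$, we freeze all parameters except those of level $m$, and we drop the subscript $m$. Let $g=f^{[m]}$ be the map obtained from $f=f_\omega$ by setting the parameters of level $m$ to zero. Then $f^{[m]}\to f$ as $m\to\infty$.

Let $\mathcal A$ be a maximal $(T,\rho/4)$-separated set for $g$. By normalizing products of bump functions, we get a partition of unity $(p_v)_{v\in\mathcal A}$ in which $p_v$ is supported in the $(T,\rho/2)$-ball of $v$ for $g$, and $\|p_v\|_{\cC^r}\le e^{O_r(T)}$. A \emph{word} is a sequence $w=(v_i)_{0\le iT<m}$ of elements of $\mathcal A$, called letters. We put
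$$
w_j=g^{j-iT}v_i\quad(iT\le j<(i+1)T,\ j<m),\qquad p_w=\prod_ip_{v_i}\circ f^{iT}.
$$
Then $\sum_wp_w=1$. We say that $x$ \emph{follows} $w$ if $|f^jx-w_j|<\rho$ for all $j<m$. Since $\iota e^{\Gamma T}=o(\rho)$, this holds on the support of $p_w$ when $m$ is large.

A random variable $X_w$ is \emph{local} if it depends only on those $\theta_y$ for which $y$ is within $6\rho$ of some $w_j$. Any quantity determined by the orbits that follow $w$, and by the derivatives of $f$ along them, is local.

A time $\tau<m$ is \emph{simple} for $w$ if $|w_\tau-w_j|>20\rho$ for all $j\ne\tau$. Its \emph{site} is a chosen $y\in Y_m$ within $\rho$ of $w_\tau$. We write $\Ex_y$ for the expectation over $\theta_y$ alone. On orbits that follow $w$, the parameter $\theta_y$ acts only at time $\tau$. For $|x-w_\tau|<2\rho$, the map sending $\iota\theta_y$ to the $1$-jet of $f$ at $x$ is a submersion, with uniform bounds.

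We will use the following fact. Push forward a smooth density on $\Theta$, rescaled to size $t$, by a smooth family of submersions with uniform bounds. Then the derivatives of order $i$ of the image density, in all variables including the parameter of the family, are
\begin{equation}\label{eq:subm}
O(t^{-D'-i}).
\end{equation}
For $t=\iota$ and fixed $i$, this is $e^{o(m)}$.

\subsection{The independence lemma}

Let $c_0=1/(4(3^D+1))$.

\begin{lemma}\label{le:ind}
Let $f_*\in\cK$ and $H>\htop(f_*)$. There is a neighborhood $\mathcal V$ of $f_*$ such that, for all $A>0$ and $0<\gamma\le1$, the following holds when $m$ is large and $f^{[m]}\in\mathcal V$. Let $I\subset[0,m)$ have at least $\gamma m$ elements. Let $X_w$ be local complex random variables with $|X_w|\le1$. Assume that $|\Ex_yX_w|\le\vartheta^2$ whenever $y$ is the site of a simple time $\tau\in I$ of $w$. Then, outside an event of probability at most $e^{-Am}$,
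$$
\Big|\sum_wX_w\Big|\le e^{mH}\big(\vartheta+e^{-c_0\gamma Hm}\big).
$$
\end{lemma}

\begin{proof}
Choose $H'$ with $\max(\htop(f_*),H/2)<H'<H$, and let $\eps=(H-H')/4$. Take $\varrho$ from Lemma \ref{le:Y}.i) for $N=M$. Take $\mathcal V$ from item iii) for $H'$ and the radius $\varrho/4$.

Fix an even integer $p$. Given a $p$-tuple of words, list their $pm$ points $w_j$, one word after another. Call an entry \emph{old} if it is within $20\rho$ of an earlier entry. We claim that for large $m$,
\begin{equation}\label{eq:count}
\sharp\{\text{tuples with at least $s$ old entries}\}\le e^{H'(pm-s)+3\eps pm}.
\end{equation}

Choose the letters in order, and consider a letter $v$ that produces $s'$ old entries. Let $\ell=\lfloor m^{1/4}/2\Gamma\rfloor$. Cover the old times greedily by disjoint intervals of length $\ell$, each starting at an old time; the last one may be shorter. Record these intervals. For each of them, record the position in the list of an earlier entry within $20\rho$ of its first point. For each complementary interval in $[0,T]$, record a Bowen ball of radius $\varrho/4$, from the cover in iii), that contains this piece of the orbit of $v$. There are $O(T/\ell)$ intervals and $\log(pm)=o(\ell)$. So there are at most $e^{H'(T-s')+o(T)}$ records.

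During an interval of the first kind, the orbit of $v$ stays $20\sqrt\rho$-close to the $g$-orbit of the recorded entry. That orbit is either already known, or is an earlier part of the orbit of $v$. By induction on time, two letters with the same record have orbits at distance at most $\varrho/2+40(T+1)\sqrt\rho<\varrho$. By Lemma \ref{le:Y}.i), at most $Ce^{\eps T}\rho^{-d}$ letters share a record. Hence there are at most $e^{H'(T-s')+2\eps T}$ choices for $v$. Multiplying, and summing over the $e^{o(m)}$ choices of the numbers $s'$, we get \eqref{eq:count}.

Call an entry \emph{isolated} if no other entry is within $20\rho$ of it. The entries that are not old are $20\rho$-separated, and each of them is either isolated or within $20\rho$ of an old entry. So the number of non-isolated entries is at most $3^D+1$ times the number of old ones.

Now expand $\Ex|\sum_wX_w|^p$ as a sum over tuples. Suppose that $p/2$ words of a tuple have an isolated entry at a time in $I$. The parameter at each corresponding site enters only one factor, so the term has modulus at most $\vartheta^p$. Every other tuple has at least $\gamma pm/2$ non-isolated entries, hence at least $2c_0\gamma pm$ old ones. By \eqref{eq:count},
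$$
\Ex\Big|\sum_wX_w\Big|^p\le e^{pm(H-\eps)}\big(\vartheta^p+e^{-c_0\gamma Hpm}\big).
$$
We conclude by Markov's inequality, with $p\eps\ge A$.
\end{proof}

\begin{remark}\label{rk:BC}
We apply the lemma as follows. Suppose that, under some open conditions on $f$ which include $\htop(f)<H$, an estimate of level $m$ can fail only on a union of $e^{O(m)}$ of these events. By Fubini and Borel--Cantelli, almost surely it holds for all large $m$ if $f_\omega\in\mathcal V$. Countably many sets $\mathcal V$ suffice. We take all constants rational and all other data in countable sets, so one null set serves for all of them.
\end{remark}

\subsection{Regular orbit segments}

Let $F$ be a diffeomorphism of a closed manifold $N$, and let $0<\eps<\chi/10$. Let $G_n(u,\chi,\eps)$ be the set of $z\in N$ for which the spaces $T_{F^iz}N$, $0\le i\le n$, carry
\begin{itemize}
\item Euclidean norms that differ from the Riemannian norm by a factor less than $e^{\eps n}$;
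\item invariant splittings $U_i\oplus S_i$ with $\dim U_i=u$, orthogonal for these norms, such that $dF$ has conorm $>e^\chi$ on $U_i$ and norm $<e^\eps$ on $S_i$ for $i<n$.
\end{itemize}
This set is open.

\begin{lemma}\label{le:reg}
\begin{itemize}
\item[i)] For any invariant measure, almost every point of index $u$ whose positive exponents exceed $\chi$ lies in $G_n(u,\chi,\eps)$ for all large $n$.
\item[ii)] Let $n$ be large, $n/2\le n'\le n$, $z\in G_n(u,\chi,\eps)$ and $\Delta=e^{-\chi n/4}$. Then $B(F^{n-n'}z,n',e^{-5\eps n})$ is covered by $e^{O(\eps)n}\Delta^{u-\dim N}$ balls of radius $\Delta$, uniformly for $F$ in a compact set.
\item[iii)] If $\nu$ is ergodic and $\varrho>0$, then $\operatorname{vol}B(z,n,\varrho)\ge e^{-n\Lambda^+(\nu)-o(n)}$ for $\nu$-a.e.\ $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Item i) is given by the tempered Lyapunov norms of Pesin theory \cite{BP}, with $U_i$ the unstable space.

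In exponential charts with the new norms, the second derivative of $F$ is $O(e^{3\eps n})$. So on balls of radius $e^{-4\eps n}$, the map $F$ is $o(1)$-close in $\cC^1$ to its linear part. Let $(v_U,v_S)$ be the difference of two orbits that stay in these balls. The inequality $|v_U|\ge|v_S|$ persists once it holds, and it makes $|v_U|$ grow by a factor $e^{\chi/2}$ at each step. Hence $|v_U|\le\max(|v_S|,\Delta)$ at the initial time. Subdividing the $S$-coordinate gives ii).

For iii), apply the graph transform to the discs $U_0+v$, where $v\in S_0$ and $|v|\le e^{-6\eps n}$. The successive graphs have small slope and stay in the charts. The induced maps on the $U$-coordinate have Jacobians within a factor $1+o(1)$ of the linear ones. So the part of each disc that stays in the charts has $u$-volume at least $e^{-n(\Lambda^+(\nu)+O(\eps))}$. Integrate over $v$ and let $\eps\to0$.
\end{proof}

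\section{The twisted operator along a hyperbolic block}\label{sec:op}

\subsection{Main Proposition}

Fix $1\le k<k'<d$. Let $Z$ be the bundle of flags $z=(x,E,E')$, where $E\subset E'$ have dimensions $k$ and $k'$. Put
$$
J(z)=|\det d_xf|_E|,\qquad \varphi(z)=\log|\det d_xf|_{E'}|-\log J(z),\qquad J_n=\prod_{j<n}J\circ\hf^j .
$$
Let $V=\ker d\pi$. The filtration $V\subset d\pi^{-1}(E)\subset TZ$ is invariant under $d\hf$. Its successive quotients are the bundles $V$, $E$ and $TM/E$ over $Z$. We may assume that $e^\Gamma$ also bounds the three induced cocycles and their inverses.

Fix a countable family of smooth \emph{cutoffs} $\zeta:Z\to[0,1]$ such that, for each compact subset of an open set, some cutoff equals $1$ near the compact set and is supported in the open set.

\begin{definition}
A cutoff $\zeta$ is \emph{$(\chi,\eta)$-adapted} to $f$ if there are an open set $U\supset\operatorname{supp}\zeta$ and continuous norms on $V$, $E$ and $TM/E$ such that
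\begin{itemize}
\item the three cocycles and their inverses have norm $<e^\Gamma$ everywhere;
\item on $U$, the conorm on $E$ is $>e^\chi$, and the norms on $V$ and $TM/E$ are $<e^\eta$.
\end{itemize}
\end{definition}

This is an open condition on $f$. A \emph{pattern} is a set $\cB\subset[0,m)$. It is \emph{hyperbolic} if $\sharp(\cB\cap[i,m))\le\eta(m-i)$ for all $0\le i<m$. Put $\zeta_j=1-\zeta$ for $j\in\cB$, and $\zeta_j=\zeta$ otherwise. For $q\in\R$, define $L=L_{m,\cB,q}$ by
$$
L\psi=(\psi\circ\hf^m)\prod_{j<m}\big(\zeta_jJe^{iq\varphi}\big)\circ\hf^j .
$$

Let $\mathbb B_t\subset\R^k$ be the ball of radius $t$, and let $r$ be an integer. An \emph{$R$-plaque} is a smooth map $\sigma:\mathbb B_2\to Z$ with $\|\sigma\|_r\le R$, such that $d_s(\pi\sigma)$ has conorm at least $1/R$ and has as its image the plane $E$ of $\sigma(s)$. Define
$$
\|\psi\|_{(R)}=\sup\Big|\int a\,(\psi\circ\sigma)\,ds\Big|,
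$$
where $\sigma$ is an $R$-plaque, $a$ is supported in $\mathbb B_1$, $|a|\le1$ and $\Lip a\le1$. In charts of $M$, affine $k$-planes with a constant flag foliate $Z$. Hence, for $R$ large,
\begin{equation}\label{eq:fol}
\Big|\int_Za\psi\,dz\Big|\le C\|a\|_{\cC^1}\|\psi\|_{(R)} .
\end{equation}

\begin{proposition}\label{pr:block}
Almost surely, $f=f_\omega$ has the following property if $h=\htop(f)>0$. For each rational $\chi>0$ there are $b,c\in(0,1)$ and $K\ge1$ such that, for each $\eps>0$, there are $r$ and $\eta_0>0$ as follows. Let $\eta<\eta_0$ be rational and let $\zeta$ be $(\chi,\eta)$-adapted. Then there are $R_0$, for which \eqref{eq:fol} holds, and $m_0$ such that, for $m\ge m_0$, $\cB$ hyperbolic, $|q|\le e^{\eta m}$ and smooth $\psi$ with $\|\psi\|_{(R_0)}\le1$:
\begin{itemize}
\item[i)] $\|e^{-mh}L\psi\|_{(R_0)}\le e^{\eps m}$;
\item[ii)] if $\|\psi\|_{\cC^1}\le e^{bm}$, then $e^{-mh}L\psi=\psi_1+\psi_2$, where
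\begin{align*}
\|\psi_1\|_{(R_0)}&\le e^{\eps m}, & \|\psi_1\|_{\cC^1}&\le e^{bm/4},\\
\|\psi_2\|_{(R_0)}&\le e^{-cm}, & \|\psi_2\|_{\cC^1}&\le e^{Km};
\end{align*}
\item[iii)] if in addition $|q|\ge e^{\eta m/8}$, one can take $\psi_1=0$.
\end{itemize}
\end{proposition}

The rest of this section proves the proposition. We choose the constants in the following order. First take $b<1$ and $\kappa$ with
$$
(3\dim Z+3)\,b\le c_0h,\qquad \kappa=\min\Big(\frac\chi2,\ \frac b{16(D'+2)}\Big),
$$
and put $c=\kappa/2$ and $\delta=e^{-\kappa m}$.

For small $\theta\in\Theta$ let $g_\theta(x)=\Pi(x+\theta(x))$. Let $\Psi\in\cC_c^\infty(\Theta)$ have integral $1$ and vanishing moments of orders $1,\dots,r$. Define a smoothing operator by
$$
S\psi=\int(\psi\circ\hat g_{\delta^2\theta})\,\Psi(\theta)\,d\theta .
$$
If $\sigma$ is an $R$-plaque, then $\hat g_\theta\circ\sigma$ is a $2R$-plaque for small $\theta$. Together with \eqref{eq:subm} and \eqref{eq:fol}, this gives
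\begin{equation}\label{eq:S}
\|S\psi\|_{(R)}\le C\|\psi\|_{(2R)},\qquad \|S\psi\|_{\cC^1}\le C\delta^{-2D'-4}\|\psi\|_{(R)} .
\end{equation}
Put $\cT=L$ if $|q|\ge e^{\eta m/8}$, and $\cT=(1-S)L$ otherwise.

By the chain rule, there is $K$ depending only on $\Gamma$ and $d$ with the following property. If $m$ is large, $|q|\le e^m$ and $\|\psi\|_{\cC^1}\le e^m$, then $L\psi$ and $(1-S)L\psi$ have $\cC^1$ norm at most $e^{Km}$ as functions of $(z,q)$.

We may assume $\eps\le\kappa/4$. Take $H\in(h,h+\eps/4)$. Take $r$ so large that Lemma \ref{le:Y} holds with $\eps/4$, and that
\begin{equation}\label{eq:r}
\kappa(r-1)\ge K+2h+3 .
\end{equation}
Finally, $\eta_0\le\eps/8$ is small in terms of all of these. The constants in $O(\eta)$ below depend only on $d,\Gamma,\chi,r$.

\subsection{Geometry of the iterated plaques}

\begin{lemma}\label{le:branch}
Let $\sigma$ be an $R$-plaque, let $m$ be large in terms of $R$, let $\cB$ be hyperbolic, and let $\tau\le m$. For small $\theta$ put $z_j=\hf^j\hat g_\theta\sigma(s)$. Consider a point $(s,\theta)$ at which $z_j\in U$ for all $j\in[0,\tau)\setminus\cB$. Let $P:\R^D\to\R^k$ be linear, of norm at most $1$, and of conorm at least $1/2$ on the plane $E$ of $z_\tau$. Put $\xi=P\pi z_\tau$, and use $(\xi,\theta)$ as local coordinates. At this point, the derivatives of orders $1,\dots,r$ satisfy:
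\begin{itemize}
\item[i)] those of $s,z_0,\dots,z_\tau$ in $(\xi,\theta)$ are at most $e^{O(\eta)m}$;
\item[ii)] if $\tau=m$, those of $s$ in $\xi$ are at most $e^{-\chi m/2}$, and those of $z_j$ in $\xi$ are at most $Ce^{-\chi(m-j)/2}$, with $C$ independent of $R$.
\end{itemize}
These bounds are uniform in a neighborhood of $f$.
\end{lemma}

\begin{proof}
Let $0\le i\le j\le\tau$. Since $\cB$ is hyperbolic, the cocycles on $V$ and $TM/E$ from time $i$ to time $j$ have norm at most $Ce^{O(\eta)(m-i)}$. The inverse of the cocycle on $E$ has norm at most $Ce^{-\chi(j-i)+O(\eta)(m-i)}$.

Differentiate, in local charts, the equations $z_0=\hat g_\theta\sigma(s)$, $z_{j+1}=\hf z_j$ and $P\pi z_\tau=\xi$. A partial derivative $(v,v_0,\dots,v_\tau)$ of $(s,z_0,\dots,z_\tau)$ solves
$$
v_0=d(\hat g_\theta\sigma)\,v+\mathbf e_0,\qquad v_{j+1}=d\hf\,v_j+\mathbf e_{j+1},\qquad P\,d\pi\,v_\tau=\mathbf e,
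$$
where $\mathbf e$ and the $\mathbf e_j$ are polynomials, with bounded coefficients, in the derivatives of lower order. This system is triangular, and we solve it in three stages.
\begin{itemize}
\item[1.] The plaque is tangent to $d\pi^{-1}(E)$, so $\mathbf e_0$ determines the component of $v_0$ in $TM/E$. Solve forward for the components in $TM/E$.
\item[2.] The last equation now gives the component of $v_\tau$ in $E$. Solve backward for the components in $E$.
\item[3.] The first equation now gives $v$ and the component of $v_0$ in $V$. Solve forward for the components in $V$.
\end{itemize}
Each stage multiplies supremum norms by at most $e^{O(\eta)m}$. Induction on the order gives i).

For ii), suppose that $|\mathbf e|\le C$ and $|\mathbf e_j|\le Ce^{-3\chi(m-j)/4}$. Summing geometric series, the first two stages bound the corresponding components by $Ce^{-(3\chi/4-O(\eta))(m-j)}$. The constant $R$ enters only through $v$ and the vertical part of $v_0$, which are at most $C(R)e^{-(3\chi/4-O(\eta))m}$. For small $\eta$ and large $m$, the third stage then gives the bounds in ii).

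The supposition is true at order $1$, where $\mathbf e_j=0$. At higher orders, $\mathbf e_j$ has no constant or linear term in the lower derivatives. So by induction $|\mathbf e|\le C$, $|\mathbf e_j|\le Ce^{-\chi(m-j)}$ for $j\ge1$, and $|\mathbf e_0|\le C(R)e^{-\chi m}$. The supposition therefore holds again for large $m$.
\end{proof}

By Lemma \ref{le:Y} and the choice of $r$, every $R$-plaque satisfies
\begin{equation}\label{eq:vol}
\int_{\mathbb B_{7/4}}J_m\circ\sigma\le C(R)e^{m(h+\eps/2)} .
\end{equation}

\begin{lemma}\label{le:push}
There is $R_0$ such that the following holds for every $R$ and all large $m$. If $\cB$ is hyperbolic, $|q|\le e^{\eta m}$, $\sigma$ is an $R$-plaque and $a$ is supported in $\mathbb B_{3/2}$, then
$$
\Big|\int a\,(L\psi\circ\sigma)\Big|\le C(R)e^{m(h+3\eps/4)}\big(\sup|a|+e^{-\chi m/2}\Lip a\big)\|\psi\|_{(R_0)} .
$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the support of $a\prod_j\zeta_j\circ\hf^j\circ\sigma$, and let $s_0\in\Omega$. Apply Lemma \ref{le:branch}.ii) with $\theta=0$, and with $P$ the orthogonal projection onto the plane $E$ of $z_m(s_0)$. When $\xi$ moves by $t$, each $z_j$ moves by at most $Ct$, and $s$ moves by at most $te^{-\chi m/2}$. So the hypotheses of that lemma persist, and the inverse branch $\xi\mapsto s$ extends to a ball of radius $3\varrho_1$, with $\varrho_1$ independent of $R$ and $m$. On this ball $\xi\mapsto\pi z_m$ is nearly an isometry. After rescaling by $\varrho_1$, the map $\xi\mapsto z_m$ is an $R_0$-plaque, with $R_0$ independent of $R$.

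Give $\mathbb B_2$ the metric pulled back by $\pi z_m$, and take a maximal $\varrho_1/2$-separated subset of $\Omega$. By \eqref{eq:vol} it has at most $C(R)e^{m(h+\eps/2)}$ points. The balls of radius $\varrho_1$ around them have bounded overlap, so they support a uniformly Lipschitz partition of unity on $\Omega$.

In each ball we change variables to $\xi$. The measure $(J_m\circ\sigma)\,ds$ is the volume of the image divided by the Jacobian of $\pi\sigma$. Its density in $\xi$ thus has $\cC^1$ norm at most $C(R)$. The product of the factors $\zeta_je^{iq\varphi}$ has Lipschitz constant at most $C(1+|q|)\sum_je^{-\chi(m-j)/2}\le Ce^{\eta m}$. The function $a$ has Lipschitz constant at most $Ce^{-\chi m/2}\Lip a$ in $\xi$. Summing over the balls gives the lemma.
\end{proof}

\subsection{Random cancellation}

Fix a function $\beta_0\in\cC_c^\infty(\R^k)$, $\beta_0\ge0$, whose integer translates sum to $1$.

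\begin{lemma}\label{le:cancel}
Almost surely, the following holds for every $R$ and all large $m$. If $\cB$ is hyperbolic, $|q|\le e^{\eta m}$, $\sigma$ is an $R$-plaque, $s_0\in\mathbb B_1$ and $\|\psi\|_{\cC^1}\le e^{bm}$, then
\begin{equation}\label{eq:cancel}
\Big|\int\beta_0\Big(\frac{s-s_0}\delta\Big)\,\cT\psi(\sigma(s))\,ds\Big|\le e^{m(h-b)} .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to $e^{O(m)}$ cases.} Treat the two ranges of $q$ separately. Sort the triples $(q,s_0,\sigma)$ according to $q$ and to the Taylor coefficients of $\sigma$ at $s_0$ of order less than $r$, all up to precision $\delta^r$. There are $e^{O(m)}$ classes. Within a class the integral varies by $O(e^{Km}\delta^r)=o(1)$. So we may keep one representative of each class.

Partition $Z$ into $O(e^{3bm\dim Z})$ Borel cells $Q$ of diameter at most $e^{-3bm}$. Replace $\psi$ on each cell by one of its values. By \eqref{eq:vol}, this changes the integral by $O(e^{m(h+\eps-2b)})$. In view of the choice of $b$, it now suffices to bound the integral by $2e^{m(h+\eps-c_0h)}$ when $\psi=1_Q$.

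Fix $\cB$, a representative and $Q$. Let $X_w$ be $e^{-\eps m/2}$ times the integral in \eqref{eq:cancel}, with $L\psi$ replaced by $(p_w\circ\pi)L1_Q$. This variable is local, and $|X_w|\le1$ by Lemma \ref{le:Y}.ii). We will show that
\begin{equation}\label{eq:Ey}
|\Ex_yX_w|\le e^{-2Hm}
\end{equation}
when $y$ is the site of any simple time $\tau$. Lemma \ref{le:ind} with $\gamma=1$ and Remark \ref{rk:BC} then give the required bound.

\medskip
\emph{Step 2: averaging over $\theta_y$.} Write
$$
(p_w\circ\pi)L1_Q=A\cdot J_\tau\cdot\big(Je^{iq\varphi}\cdot\Xi\circ\hf\big)\circ\hf^\tau .
$$
Here $A$ collects the factors $p_{v_i}$ and $\zeta_j$ at times $\le\tau$, and the phases at times $<\tau$. The function $\Xi$ collects all the factors at later times, and we set it to zero on orbits that do not follow the rest of $w$. The functions $A$ and $\Xi$ do not depend on $\theta_y$. Neither do $J_\tau$ and $\hf^\tau$ on the support of $A$. Since $\rho\to0$, the second bound in Lemma \ref{le:Y}.ii) gives $\int_Z|\Xi|\le e^{o(m)}$.

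For $|\pi z-w_\tau|<2\rho$, the map $\iota\theta_y\mapsto(\hf z,\varphi(z))\in Z\times\R$ is a submersion. Indeed, linear maps act transitively on flags, and a dilation of $E'/E$ fixes the flag and changes $\varphi$. By \eqref{eq:subm},
$$
\Phi(z):=\Ex_y\big[J(z)e^{iq\varphi(z)}\Xi(\hf z)\big]=\int_Z\int_\R e^{iqt}\,\mathsf k(z,z',t)\,\Xi(z')\,dt\,dz',
$$
where $\mathsf k$ is smooth, has bounded support in $t$, and has derivatives of any fixed order bounded by $e^{o(m)}$. We differentiate in $z$, or integrate by parts in $t$. For every fixed $n$ this gives
\begin{equation}\label{eq:Phi}
\|\Phi\|_{\cC^r}\le e^{o(m)},\qquad \sup|\Phi|\le|q|^{-n}e^{o(m)} .
\end{equation}
If $|q|\ge e^{\eta m/8}$, the second bound with $n$ large, together with Lemma \ref{le:Y}.ii), proves \eqref{eq:Ey}.

\medskip
\emph{Step 3: the case $\cT=(1-S)L$.} For small $\theta$ put
$$
\mathsf H(\theta)=\int\beta_0\Big(\frac{s-s_0}\delta\Big)\,\big(A\cdot J_\tau\cdot\Phi\circ\hf^\tau\big)(\hat g_\theta\sigma(s))\,ds,
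$$
so that $e^{\eps m/2}\Ex_yX_w=\mathsf H(0)-\int\mathsf H(\delta^2\theta)\Psi(\theta)\,d\theta$.

Insert a fixed finite partition of unity in the variable $z_\tau$, on each piece of which one projection $P$ is admissible in Lemma \ref{le:branch}. On each piece, change variables from $s$ to $\xi=P\pi z_\tau$, summing over the local inverse branches. This replaces $J_\tau\,ds$ by $d\xi$, times a fixed smooth function of $z_\tau$, divided by the Jacobian of $g_\theta\pi\sigma$ at $s$.

The integrand is smooth and compactly supported, so we may differentiate in $\theta$ at fixed $\xi$, branch by branch. Use Lemma \ref{le:branch}.i), the first bound in \eqref{eq:Phi}, $\|p_v\|_{\cC^r}\le e^{o(m)}$ and $|q|\le e^{\eta m}$. The derivatives of order at most $r-1$ of each term are then bounded by $\delta^{-(r-1)}e^{O(\eta)m}$. The integral over $\xi$ of the number of contributing branches is at most the volume of their image, which is $O(e^{\eps m/4})$ by Lemma \ref{le:Y}.ii). Hence
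$$
\|\mathsf H\|_{\cC^{r-1}}\le\delta^{-(r-1)}e^{(\eps+O(\eta))m}.
$$
Taylor's formula and the vanishing moments of $\Psi$ give $|\Ex_yX_w|\le\delta^{r-1}e^{(\eps+O(\eta))m}$. By \eqref{eq:r}, this proves \eqref{eq:Ey}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:block}]
Item i) follows from Lemma \ref{le:push}. Put $\psi_2=e^{-mh}\cT\psi$, so that $\psi_1$ is either $0$ or $e^{-mh}SL\psi$. The bounds on $\psi_1$ follow from \eqref{eq:S} and Lemma \ref{le:push}, since $(2D'+4)\kappa+\eps<b/4$. The $\cC^1$ bound on $\psi_2$ holds by the choice of $K$.

Let $a$ be a weight in the definition of $\|\cdot\|_{(R_0)}$. Write
$$
a(s)=\sum_{s_0\in\delta\mathbb Z^k}a(s_0)\,\beta_0\Big(\frac{s-s_0}\delta\Big)+a'(s),
$$
so that $\sup|a'|\le C\delta$ and $\Lip a'\le C$. Apply Lemma \ref{le:cancel} to the $O(\delta^{-k})$ nonzero terms of the sum. Apply Lemma \ref{le:push}, with $R=2R_0$, to $a'$. For large $m$ we get
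$$
\|\psi_2\|_{(R_0)}\le C\delta^{-k}e^{-bm}+Ce^{\eps m}\big(\delta+e^{-\chi m/2}\big)\le e^{-cm}.\qedhere
$$
\end{proof}

\section{Exponents of the measures of maximal entropy}\label{sec:hyp}

\begin{proposition}\label{pr:hyp}
Almost surely, if $\htop(f_\omega)>0$, then every ergodic m.m.e.\ of $f_\omega$ is hyperbolic.
\end{proposition}

Let $f$ satisfy Proposition \ref{pr:block} for all $k<k'$, with $h=\htop(f)>0$. Suppose that an ergodic m.m.e.\ $\mu$ has $k$ positive and $k'>k$ non-negative exponents. Ruelle's inequality for $f^{\pm1}$ gives $k\ge1$ and $k'<d$. Let $\chi>0$ be rational and smaller than $\lambda_k(\mu)$.

Lift $\mu$ to a measure $\hat\mu$ on $Z$ by taking for $E$ and $E'$ the unstable and center-unstable Oseledets spaces. The exponents of $\hat\mu$ exceed $\chi$ on $E$, are non-positive on $TM/E$, and are negative on $V$. Hence
\begin{equation}\label{eq:muhat}
\Lambda^+(\hat\mu)=\int\log J\,d\hat\mu,\qquad\int\varphi\,d\hat\mu=0 .
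\end{equation}

Take $b,c,K$ from Proposition \ref{pr:block}, and put
$$
\alpha=\frac c{2(K+c)},\qquad \eps=\frac{\alpha b}8 .
$$
This determines $r$ and $\eta_0$. Let $\eta<\eta_0$ be a small rational number. It is fixed at the end of the proof of Lemma \ref{le:decay}, in terms of $\eps$, $\Gamma$ and $d$ only.

Let $A$ be one of the three cocycles. Let $s=\chi$ for $E$, and $s=\eta$ for the other two. For large $n$, use the norm $|v|'=\sum_{j<n}e^{-sj}|A^jv|$. The bound $e^\Gamma$ still holds for this norm, and
$$
|Av|'=e^s\big(|v|'-|v|+e^{-sn}|A^nv|\big).
$$
So the inequalities required on $U$ hold on an open set whose $\hat\mu$-measure tends to $1$ as $n\to\infty$. We can therefore fix a $(\chi,\eta)$-adapted cutoff $\zeta$ that equals $1$ near a compact set $Q_0$ with $\hat\mu(Q_0)>1-\eta^2/2$.

Define
$$
W_n=\sum_{\substack{\cB\subset[0,n)\\ \sharp\cB\le\eta^2n}}\ \prod_{j<n}\zeta_j\circ\hf^j,\qquad
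\mathcal Z_n(t)=e^{-nh}\int_ZW_nJ_n\exp\Big(t\sum_{j<n}\varphi\circ\hf^j\Big)dz .
$$
The sum over all patterns would be equal to $1$. Thus $0\le W_n\le1$, and $W_n(z)=1$ if $\zeta(\hf^jz)=1$ for all but at most $\eta^2n$ times $j<n$. The function $\mathcal Z_n$ is entire.

\subsection{Bounds in the strip}

\begin{lemma}\label{le:strip}
We have $|\mathcal Z_n(t)|\le e^{o(n)}$ uniformly for $0\le\operatorname{Re}t\le1$, and $\mathcal Z_n(1/2)\ge e^{-o(n)}$.
\end{lemma}

\begin{proof}
In the strip, the integrand has modulus at most $\|\wedge^kdf^n\|+\|\wedge^{k'}df^n\|$. Lemma \ref{le:Y} gives the upper bound.

Let $\eps'>0$ and let $\varrho$ be small. By Katok's entropy formula \cite{Ka}, for large $n$ every set of $\hat\mu$-measure at least $1/2$ contains $e^{n(h-\eps')}$ points with disjoint $(n,\varrho)$-balls. Take these points among those for which Lemma \ref{le:reg}.iii) and the ergodic theorem for $\log J$, $\varphi$ and $1_{Q_0}$ hold uniformly.

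On each of these balls $W_n=1$. By \eqref{eq:muhat} and uniform continuity, the integrand at $t=1/2$ is at least $e^{n(\Lambda^+(\hat\mu)-\eps')}$ there. Each ball has volume at least $e^{-n(\Lambda^+(\hat\mu)+\eps')}$. Hence $\mathcal Z_n(1/2)\ge e^{-3\eps'n}$.
\end{proof}

\subsection{Decay on the imaginary axis}

\begin{lemma}\label{le:decay}
There are $q_0$ and $C$ such that $|\mathcal Z_n(iq)|\le Ce^{-\eps n/2}$ for all $n$ and all $q\in[q_0,q_0+1]$.
\end{lemma}

\begin{proof}
Take $R_0$ and $m_0$ from Proposition \ref{pr:block}, increasing $m_0$ if needed. Put $q_0=e^{\eta m_0/2}$. Then $q\le e^{\eta m}$ for $m\ge m_0$, and $q\ge e^{\eta m/8}$ for $m\le4m_0$.

Fix a pattern $\cB\subset[0,n)$ with $\sharp\cB\le\eta^2n$. Call $j\in[0,n]$ a \emph{hyperbolic time} if $\sharp(\cB\cap[i,j))\le\eta(j-i)$ for all $0\le i<j$. Let $\mathsf n(j)$ be the number of non-hyperbolic times in $[0,j]$. Going backward, we can cover these times by disjoint intervals $(i,j]$ for which the inequality fails. So $\mathsf n(n)\le\sharp\cB/\eta\le\eta n$.

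Let $\mathcal L_{i,j}$ be $e^{-(j-i)h}$ times the operator $L$ of the pattern $\cB\cap[i,j)$, shifted to start at $0$. Then $\mathcal L_{0,j}=\mathcal L_{0,i}\mathcal L_{i,j}$. We claim that there is $C_*$, independent of $n$, $\cB$ and $q$, such that
\begin{equation}\label{eq:induc}
\Big|\int_Z\mathcal L_{0,j}\psi\Big|\le C_*\exp\big(\alpha\ell-\eps j+\mathsf n(j)\big)
\end{equation}
whenever $j$ is a hyperbolic time, $\ell\ge0$, $\|\psi\|_{(R_0)}\le1$ and $\|\psi\|_{\cC^1}\le e^\ell$.

We argue by induction on $j$. Let $m_1=\max(m_0,\lceil\ell/b\rceil)$. If $j<m_0$, the claim follows from \eqref{eq:fol} after a change of variables. If $m_0\le j<m_1$, then $\ell>bj$, and the claim follows from \eqref{eq:fol} and item i) of Proposition \ref{pr:block}. These two cases fix $C_*$.

Let $j\ge m_1$, and let $j-m$ be the largest hyperbolic time that is at most $j-m_1$. Then $\mathsf n(j)-\mathsf n(j-m)\ge m-m_1$. Proposition \ref{pr:block} splits $\mathcal L_{j-m,j}\psi$ as $\psi_1+\psi_2$, with $\psi_1=0$ if $m\le4m_0$. Apply the induction hypothesis at time $j-m$ to $e^{-\eps m}\psi_1$ and to $e^{cm}\psi_2$. It remains to check that
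$$
1_{\{m>4m_0\}}\,e^{(2\eps+\alpha b/4)m}+e^{(\eps-c+\alpha(K+c))m}\le e^{\alpha\ell+m-m_1}.
$$
The right side is at least $1$, and the second term is at most $e^{-cm/4}\le1/2$. If $m>4m_0$, the first term is $e^{\alpha bm/2}$. In that case, since $m_1\le m_0+\ell/b$ and $\alpha b\le1$,
$$
\alpha\ell+m-m_1\ge\alpha b(m-m_0)\ge3\alpha bm/4 .
$$
So the first term is at most half of the right side. This proves \eqref{eq:induc}.

Now let $j\ge n-\eta n$ be the last hyperbolic time. The function $\mathcal L_{j,n}1$ has $\cC^1$ norm at most $Ce^{K'\eta n}$, where $K'$ depends only on $\Gamma$ and $d$. By \eqref{eq:induc} with $\ell=0$,
$$
\Big|\int_Z\mathcal L_{0,n}1\Big|\le Ce^{-\eps n+(K'+2)\eta n}.
$$
The number $\mathcal Z_n(iq)$ is the sum of these integrals over the patterns. The exponential growth rate of the number of patterns tends to $0$ with $\eta$. We fix $\eta$ so small that this rate plus $(K'+2)\eta$ is less than $\eps/2$.
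\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:hyp}]
The function $\log|\mathcal Z_n|$ is subharmonic and bounded above on the closed strip. Let $\varpi>0$ be the harmonic measure of the boundary segment $i[q_0,q_0+1]$, seen from $1/2$. The upper bounds in Lemmas \ref{le:strip} and \ref{le:decay} give
$$
\log\mathcal Z_n(1/2)\le-\varpi\eps n/2+o(n).
$$
This contradicts the lower bound in Lemma \ref{le:strip}.
\end{proof}

\section{Entropy carried by discs of small dimension}\label{sec:thin}

\subsection{Thin sequences}

\begin{definition}
Let $F\in\Diff(N)$. A sequence of open sets $G_m\subset N$ is \emph{$k$-thin} if there are $c>0$ and $r$ with the following property. For every $\varrho>0$ and all large $m$, the image of each unit $\cC^r$ $k$-disc meets $G_m$ in a set that is covered by $e^{m(\htop(F)-c)}$ $(m,\varrho)$-balls.
\end{definition}

For $g\in\Diff(M)$, let $F_g$ denote one of the following maps: $g$ or $g^{-1}$ on $N=M$, or $\hat g$ on $N=\Gr_j$.

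\begin{proposition}\label{pr:thin}
Almost surely, $f=f_\omega$ has the following property if $h=\htop(f)>0$. For each of the maps $F_f$, all $k<u$ and all rational $\chi>0$, there is $\eps>0$ such that the sequence $G_m=G_m(u,\chi,\eps)$ is $k$-thin.
\end{proposition}

\begin{proof}
We first treat $F=\hf$, which includes the case $F=f$. Let $\Delta=e^{-\chi m/4}$, and let $\eps,\gamma>0$ be small. Cut the cube into cubes of side comparable to $\Delta^{1/r}$, and sort the pieces by their Taylor coefficients. This gives a family of $e^{O(m)}$ unit discs such that every unit $\cC^r$ $k$-disc lies in the $\Delta$-neighborhood of $O(\Delta^{-k/r})$ members of the family.

Fix a member $\sigma$. Put $X_w=1$ if there is $z\in G_m$ within distance $\Delta$ of $\sigma$ such that $\pi z$ follows $w$, and $X_w=0$ otherwise. This variable is local. Let $\tau\le\gamma m$ be a simple time with site $y$, and freeze all parameters except $\theta_y$.

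Let $\Omega$ be the set of points $F^{\tau+1}z$, where $\theta_y$ takes any value, $z\in G_m$, and $\pi z$ follows $w$. The next $n'=m-\tau-1$ iterates do not depend on $\theta_y$ along or near the orbits of these points. By Lemma \ref{le:Y}.i), $\Omega$ is covered by $e^{O(\eps)m}$ $(n',e^{-5\eps m})$-balls centered in $\Omega$. By Lemma \ref{le:reg}.ii), it is therefore covered by $e^{O(\eps)m}\Delta^{u-\dim N}$ balls of radius $\Delta$. So the $2\Delta e^{\Gamma(\tau+1)}$-neighborhood $\Omega'$ of $\Omega$ has volume at most $e^{O(\eps+\gamma)m}\Delta^u$.

Cover the $\Delta$-neighborhood of $\sigma$ by $O(\Delta^{-k})$ balls of radius $\Delta$. In each ball choose, if possible, a point $z'$ whose projection follows $w$ up to time $\tau$. Neither this choice nor $F^\tau z'$ depends on $\theta_y$. If $X_w=1$, then $F^{\tau+1}z'\in\Omega'$ for one of the chosen points. By \eqref{eq:subm}, the law of $F^{\tau+1}z'$ has density at most $e^{o(m)}$. For small $\eps$ and $\gamma$ we get
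$$
\Ex_yX_w\le e^{O(\eps+\gamma)m}\Delta^{u-k}\le e^{-\chi m/8}.
$$

Put $c_1=\min(\chi/16,c_0\gamma h)$. Choose $H\in(h,h+c_1/4)$ and $r>k\chi/c_1$. By Lemma \ref{le:ind} and Remark \ref{rk:BC}, almost surely $\sum_wX_w\le2e^{m(H-c_1)}$ for all large $m$ and all members $\sigma$. By Lemma \ref{le:Y}.i), the points whose projection follows a given word are covered by $e^{o(m)}$ $(m,\varrho)$-balls. So the sequence is $k$-thin, with $c=c_1/4$.

For $F=f^{-1}$, read the words backward from time $m$, and use the simple times $\tau\ge m-1-\gamma m$. The map $\iota\theta_y\mapsto f^{-1}x$ is a submersion at the relevant points, by the implicit function theorem. The rest of the proof is unchanged.
\end{proof}

\subsection{Measures of large entropy avoid thin sequences}

\begin{lemma}\label{le:thin}
Let $F\in\Diff(N)$ have entropy $h>0$, let $(G_m)$ be $k$-thin, and let $0<p<1$. There is $\delta\in(0,h)$ such that, for every large $m$, the following holds for all $F'$ in a neighborhood of $F$ that depends on $m$.
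\begin{itemize}
\item[i)] Every $F'$-ergodic measure $\nu$ of index at most $k$ with $\nu(G_m)>p$ has entropy at most $h-\delta$.
\item[ii)] If $\htop(F')>h-\delta$, then the sets $G'_n=\{z:\sharp\{0\le j<n:F'^jz\in G_m\}>pn\}$ form a $k$-thin sequence for $F'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $c<h$ be a thinness constant. Put $\delta=pc/2$ and $\eps=pc/6$. Apply Theorem \ref{th:Y} with $r$ large. For large $m$ and for $F'$ near $F$, each unit $\cC^r$ $k$-disc is covered by $e^{m(h+2\eps)}$ $m$-charts, and its part in $G_m$ is covered by $e^{m(h-c+2\eps)}$ $m$-charts.

A point of $G_n'$ has more than $pn/m$ visits to $G_m$ in some residue class of times modulo $m$. Fix this class and the set of visits in it. There are at most $m2^{n/m+1}$ choices. Composing the charts block by block, we cover the part of the disc in $G'_n$ by
$$
Ce^{n(h-pc+3\eps)}=Ce^{n(h-\delta)}
$$
$n$-charts. This proves ii).

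For i), some set of positive $\nu$-measure is contained in $G_n'$ for all large $n$. It has positive conditional measure on some local unstable manifold, which is a smooth disc of dimension at most $k$. By Ledrappier--Young \cite[Section 7.2]{LY}, the conditional measure of almost every intrinsic $(n,\varrho)$-ball in the unstable manifold decays at a lower exponential rate that tends to $h_{F'}(\nu)$ as $\varrho\to0$. The image of each $n$-chart is covered by $C(\varrho)$ such balls. Hence $h_{F'}(\nu)\le h-\delta$.
\end{proof}

A \emph{$k$-limit} of $F$ is a limit of ergodic measures of index at most $k$, for maps $F_n\to F$, whose entropies tend to $\htop(F)>0$. Since the sets $G_m$ are open, item i) shows that
\begin{equation}\label{eq:limit}
\nu(G_m)\longrightarrow0\quad\text{for every $k$-limit $\nu$ and every $k$-thin sequence $(G_m)$.}
\end{equation}

Call $f$ \emph{typical} if it has positive entropy and satisfies the conclusions of Propositions \ref{pr:hyp} and \ref{pr:thin}. Such a map has a hyperbolic ergodic m.m.e., since m.m.e.'s exist \cite{Ne}. By the proof of Corollary \ref{cor:htop}, $\htop$ is continuous at $f$.

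\begin{proposition}\label{pr:index}
Let $f$ be typical.
\begin{itemize}
\item[i)] Every $k$-limit of $F_f$ has index at most $k$ almost everywhere.
\item[ii)] Let $g_n\to f$, and let $\nu_n$ be a $k$-limit of $F_{g_n}$. For each $n$, choose an ergodic component $\nu_n'$ of $\nu_n$ outside a suitable null set. Then every accumulation point of $(\nu_n')$ has index at most $k$ almost everywhere.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the countably many sequences $(G_m)$ of Proposition \ref{pr:thin} with $u>k$. By Lemma \ref{le:reg}.i), an invariant measure $\nu$ with $\nu(G_m)\to0$ for all of them has index at most $k$ almost everywhere. So i) follows from \eqref{eq:limit}.

For ii), fix one of these sequences, a rational $p$ and a large $m$. For large $n$, Lemma \ref{le:thin}.ii) applies to $F_{g_n}$, because $\htop(g_n)\to\htop(f)$. By \eqref{eq:limit} for $F_{g_n}$ and the ergodic theorem, almost every component of $\nu_n$ gives $G_m$ mass at most $p$. Discard the countably many null sets that arise in this way. For each $p$, any accumulation point $\nu$ then satisfies $\nu(G_m)\le p$ for all large $m$.
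\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Continuity of the exponents at a typical map}

On $\Gr_j$ put $J(x,E)=|\det d_xf|_E|$. Let $\hat\nu$ be an ergodic lift to $\Gr_j$ of an ergodic measure $\nu$. The exponents of $\nu$ are those of $\hat\nu$ on $E$, whose sum is $\int\log J\,d\hat\nu$, together with those on $TM/E$. The vertical bundle is $\operatorname{Hom}(E,TM/E)$, so its exponents are the differences between the two groups. Hence the index of $\hat\nu$ is at least that of $\nu$, and
\begin{equation}\label{eq:lift}
\hat\nu\text{ and }\nu\text{ have the same index}\iff\int\log J\,d\hat\nu=\Lambda_j(\nu).
\end{equation}
Such a lift always exists: take one carried by the planes that lie between two consecutive fast Oseledets subspaces. If $\nu$ is $\chi$-hyperbolic of index $j$, then every ergodic lift that fails these conditions has $\int\log J\,d\hat\nu\le\Lambda_j(\nu)-2\chi$.

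\begin{proposition}\label{pr:typ}
Let $f$ be typical, and let $(f_n,\nu_n)$ approximate $f$ in entropy with limit $\mu$. Then almost all ergodic components of $\mu$ are hyperbolic with the same index, and $\lambda_i(\nu_n)\to\lambda_i(\mu)$ for all $i$.
\end{proposition}

\begin{proof}
We may pass to subsequences. Assume that all $\nu_n$ have $k$ positive and $k^-$ negative exponents. By Proposition \ref{pr:index}.i) for $f$ and $f^{-1}$, $\mu$-almost every point has at most $k$ positive and at most $k^-$ negative exponents. Almost every component of $\mu$ is an m.m.e., so it is hyperbolic. Since $k+k^-\le d$, its index is $k$.

Fix $j$, and take ergodic lifts $\hat\nu_n$ of index $k$ to $\Gr_j$. We may assume that they converge. Their limit $\hat\mu$ is a $k$-limit of $\hf$, so almost all of its components have index $k$. By \eqref{eq:lift}, and since $\log J$ depends continuously on the point and on the map,
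$$
\lim_{n\to\infty}\Lambda_j(\nu_n)=\int\log J\,d\hat\mu=\Lambda_j(\mu).\qedhere
$$
\end{proof}

\subsection{Passing to a neighborhood}

\begin{proposition}\label{pr:open}
Every typical $f$ has a neighborhood in which all maps have positive entropy and satisfy items 1) and 2) of Theorem \ref{th:main}.
\end{proposition}

\begin{proof}
There are $\chi>0$, $h_0\in(0,\htop(f))$ and a neighborhood of $f$ in which all ergodic measures of entropy greater than $h_0$ are $\chi$-hyperbolic. Otherwise some sequence approximating $f$ in entropy would have an exponent tending to $0$, which contradicts Proposition \ref{pr:typ}. We may assume that $\htop>h_0$ in this neighborhood.

Suppose that there are maps $g_n\to f$ for which 1) or 2) fails with this $\chi$. For each $n$, take a sequence that approximates $g_n$ in entropy and shows the failure. Its terms are eventually $\chi$-hyperbolic, and its limit $\mu_n$ is an m.m.e.\ of $g_n$. After extracting subsequences, we may assume that the terms have an index $k$ independent of $n$, that their lifts by the unstable spaces converge to a $k$-limit $\hat\mu_n$ of $\hat g_n$ on $\Gr_k$, and that one of the following two cases holds for all $n$.

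\medskip
\emph{Case 1: the index of $\mu_n$ is not $k$ almost everywhere.} Suppose that it exceeds $k$ on a set of positive measure for infinitely many $n$. The opposite case is treated in the same way, with the inverse maps and $d-k$. Choose components $\mu_n'$ of index greater than $k$ that are m.m.e.'s and avoid the null sets of Proposition \ref{pr:index}.ii). A subsequence of $(g_n,\mu_n')$ approximates $f$ in entropy. Its limit has index greater than $k$ by Proposition \ref{pr:typ}, and at most $k$ by Proposition \ref{pr:index}.ii). This is a contradiction.

\medskip
\emph{Case 2: the index is $k$ almost everywhere, and $\int\log J\,d\hat\mu_n\ne\Lambda_k(\mu_n)$.} Avoiding the null sets again, choose components $\hat\mu'_n$ of $\hat\mu_n$ that project to m.m.e.'s $\mu_n'$ of index $k$ and satisfy $\int\log J\,d\hat\mu_n'\le\Lambda_k(\mu_n')-2\chi$. Let $\hat\mu$ be an accumulation point, with projection $\mu$. By Proposition \ref{pr:typ}, $\mu$ has index $k$ almost everywhere, and
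$$
\int\log J\,d\hat\mu\le\Lambda_k(\mu)-2\chi .
$$
By Proposition \ref{pr:index}.ii), $\hat\mu$ also has index $k$ almost everywhere. This contradicts \eqref{eq:lift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cO$ be the union of the open neighborhoods given by Proposition \ref{pr:open}. By Propositions \ref{pr:hyp} and \ref{pr:thin}, every neighborhood of every $f_0$ contains a map that is typical or has zero entropy. So $\cO\cup\{\htop=0\}$ is dense, and the typical maps are dense in $\cO$. The union is a $G_\delta$ because $\htop$ is upper semi-continuous.

It remains to prove item 3). For $\eps>0$, let $\cO_\eps$ be the set of $f\in\cO$ for which there are $n\ge1$ and $\delta>0$ such that
$$
\frac1n\int\log\|\wedge^jdg^n\|\,d\nu\le\Lambda_j(\nu)+\eps
$$
for all $j$, all $g$ near $f$, and all $g$-ergodic $\nu$ with $h_g(\nu)>\htop(g)-\delta$. This set is open. The left side is continuous in $(g,\nu)$, is at least $\Lambda_j(\nu)$, and decreases to $\Lambda_j(\nu)$ along $n=2^i$.

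Every typical $f$ lies in $\cO_\eps$. Otherwise, for some $j$, there is a sequence $(g_i,\nu_i)$ that approximates $f$ in entropy and violates the inequality for each fixed power of $2$ when $i$ is large. Its limit $\mu$ satisfies $\Lambda_j(\mu)\ge\limsup\Lambda_j(\nu_i)+\eps$, which contradicts Proposition \ref{pr:typ}.

Thus $\bigcap_{i\ge1}\cO_{1/i}$ is a dense $G_\delta$ subset of $\cO$. Let $f$ belong to it, and let $(f_n,\nu_n)$ approximate $f$ in entropy with limit $\mu$. The defining inequalities and the continuity of $\htop$ give $\Lambda_j(\mu)\le\liminf\Lambda_j(\nu_n)$. Since $\Lambda_j$ is upper semi-continuous, $\Lambda_j(\nu_n)\to\Lambda_j(\mu)$ for all $j$. This is item 3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} Alves, J. F. SRB measures for non-hyperbolic systems with multidimensional expansion. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{33} (2000)

\bibitem{ACW} Avila, A., Crovisier, S. \& Wilkinson, A. $C^1$ density of stable ergodicity. \emph{Adv. Math.} \textbf{379} (2021)

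\bibitem{AV} Avila, A. \& Viana, M. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} \textbf{181} (2010)

\bibitem{BP} Barreira, L. \& Pesin, Y. \emph{Nonuniform Hyperbolicity}. Cambridge University Press (2007)

\bibitem{B} Burguet, D. Maximal measure and entropic continuity of Lyapunov exponents for $\cC^r$ surface diffeomorphisms with large entropy. \emph{Ann. Henri Poincar\'e} \textbf{25} (2024)

\bibitem{BLT} Burguet, D., Liao, G. \& Tong, Y. Entropic continuity of Lyapunov exponents in arbitrary dimension. arXiv:2611.34165 (2026)

\bibitem{Bu} Buzzi, J. Intrinsic ergodicity of smooth interval maps. \emph{Israel J. Math.} \textbf{100} (1997)

\bibitem{BCS1} Buzzi, J., Crovisier, S. \& Sarig, O. Measures of maximal entropy for surface diffeomorphisms. \emph{Ann. of Math.} \textbf{195} (2022)

\bibitem{BCS2} Buzzi, J., Crovisier, S. \& Sarig, O. Continuity properties of Lyapunov exponents for surface diffeomorphisms. \emph{Invent. Math.} \textbf{230} (2022)

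\bibitem{BCS3} Buzzi, J., Crovisier, S. \& Sarig, O. Strong positive recurrence and exponential mixing for diffeomorphisms. arXiv:2501.07455 (2025)

\bibitem{BFT} Buzzi, J., Fisher, T. \& Tahzibi, A. A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{55} (2022)

\bibitem{DL1} Delplanque, A. \& Li, H. Continuity of Lyapunov exponents for $\cC^r$ one-dimensional maps. arXiv preprint (October 2025)

\bibitem{DL2} Delplanque, A. \& Li, H. Strong positive recurrence for strongly entropy expanding maps. arXiv:2610.29814 (2026)

\bibitem{Do} Dolgopyat, D. On decay of correlations in Anosov flows. \emph{Ann. of Math.} \textbf{147} (1998)

\bibitem{GL} Gou\"ezel, S. \& Liverani, C. Banach spaces adapted to Anosov systems. \emph{Ergodic Theory Dynam. Systems} \textbf{26} (2006)

\bibitem{Gr} Gromov, M. Entropy, homology and semialgebraic geometry. \emph{Ast\'erisque} \textbf{145--146} (1987)

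\bibitem{KH} Kaloshin, V. \& Hunt, B. Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. \emph{Ann. of Math.} \textbf{165} (2007)

\bibitem{Ka} Katok, A. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} \textbf{51} (1980)

\bibitem{Ko} Kozlovski, O. An integral formula for topological entropy of $C^\infty$ maps. \emph{Ergodic Theory Dynam. Systems} \textbf{18} (1998)

\bibitem{LY} Ledrappier, F. \& Young, L.-S. The metric entropy of diffeomorphisms, Part II. \emph{Ann. of Math.} \textbf{122} (1985)

\bibitem{Ne} Newhouse, S. Continuity properties of entropy. \emph{Ann. of Math.} \textbf{129} (1989)

\bibitem{OW} Ornstein, D. \& Weiss, B. Entropy and data compression schemes. \emph{IEEE Trans. Inform. Theory} \textbf{39} (1993)

\bibitem{Pr} Przytycki, F. An upper estimation for topological entropy of diffeomorphisms. \emph{Invent. Math.} \textbf{59} (1980)

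\bibitem{RRTU} Rodriguez Hertz, F., Rodriguez Hertz, M. A., Tahzibi, A. \& Ures, R. Maximizing measures for partially hyperbolic systems with compact center leaves. \emph{Ergodic Theory Dynam. Systems} \textbf{32} (2012)

\bibitem{Ts} Tsujii, M. Physical measures for partially hyperbolic surface endomorphisms. \emph{Acta Math.} \textbf{194} (2005)

\bibitem{Yo} Yomdin, Y. Volume growth and entropy. \emph{Israel J. Math.} \textbf{57} (1987)

\end{thebibliography}

\end{document}
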